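\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Div}{\operatorname{Div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Positive Mass and Compactness for the CR Yamabe Problem]{The CR Positive Mass Theorem and Compactness in Dimension Five for the CR Yamabe Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the positive solutions of the CR Yamabe equation, together with those of its subcritical approximations, form a compact set on every closed connected strictly pseudoconvex CR manifold of dimension five other than the standard sphere. Nothing is assumed about the mass, the Chern tensor or the topology. The main step is a CR positive mass theorem in all dimensions $2n+1\ge5$, which requires neither sphericity nor a spin structure. It follows from a divergence identity for a positive harmonic function on a possibly singular K\"ahler--Einstein filling.
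\end{abstract}

\maketitle

\section{Introduction}

On a closed Riemannian manifold $(M,g_0)$ of dimension $N\ge3$, the metric $u^{\frac4{N-2}}g_0$ has constant scalar curvature $c$ exactly when
\[
-\tfrac{4(N-1)}{N-2}\Delta_{g_0}u+R_{g_0}u=c\,u^{\frac{N+2}{N-2}}.
\]
For $c>0$ there may be many solutions. Schoen conjectured that they form a compact set unless $M$ is conformal to the round sphere. Khuri, Marques and Schoen \cite{KMS} derived this from the positive mass theorem for $N\le24$, and it fails for $N\ge25$ \cite{B,BM}.

The same question arises in the \emph{CR Yamabe problem} of Jerison and Lee \cite{JL1}. Let $(M,J,\theta)$ be a closed connected strictly pseudoconvex CR manifold of dimension $2n+1$, with Webster curvature $R$ and conformal sub-Laplacian
\[
L=-b_n\Delta_b+R,\qquad b_n=2+\tfrac2n .
\]
Put $\mathcal M_p=\{u>0: Lu=u^p\}$. For $p=1+\frac2n$ its elements give the contact forms $u^{2/n}\theta$ of Webster curvature one.

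In dimension three, Afeltra \cite{A} proved compactness when the mass is positive at every point. This covers embeddable manifolds other than the sphere \cite{CMY,T}, while in general compactness can fail \cite{AP}. In dimension five, Afeltra, Ho and Pinamonti obtained the following result.

\begin{theorem}[Theorem 1.3 in \cite{AHP}]\label{old}
If $n=2$, the CR Yamabe constant is positive, and the $p$-mass is positive at every point, then $\bigcup_{1+\epsilon\le p\le2}\mathcal M_p$ is compact in the H\"older spaces $\Gamma^{k,\alpha}$ for every $\epsilon>0$.
\end{theorem}

Ahmedou, Tang, Wang and Zhang \cite{ATWZ} replaced the condition on the mass by nonvanishing conditions on the Chern tensor $S$ and its derivatives. For $n=2$ they require that $S$ vanish nowhere. They also constructed counterexamples to compactness for all $n\ge35$. Our first result removes the extra hypotheses of both papers in dimension five.

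\begin{theorem}\label{compact}
Let $M$ be a closed connected strictly pseudoconvex CR manifold which is not CR equivalent to the standard sphere. Suppose that $n=2$, or that $n\ge3$ and $M$ is spherical. Then for all $\epsilon>0$, $k\in\mathbb N$ and $0<\alpha<1$ there is $C$ such that
\[
C^{-1}\le u\le C,\qquad \|u\|_{\Gamma^{k,\alpha}}\le C
\]
for every $u\in\bigcup_{1+\epsilon\le p\le1+2/n}\mathcal M_p$. In particular this set is compact in $\Gamma^{k,\alpha}$.
\end{theorem}

The missing ingredient was a positive mass theorem. For $n\ge2$, positivity of the constant term of the Green function was known for spherical manifolds. Cheng, Chiu and Yang \cite{CCY} proved it for $n\ge3$, and for $n=2$ under an integrability condition. Cheng and Chiu \cite{CC} proved it for $n=2$ under a spin condition. See the survey \cite{C}. The problem of removing such hypotheses is recorded as open in \cite{AHP}.

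We define the mass $A_q$ as the constant term of the $U(n)$-average of the Green function with pole $q$, in Chern--Moser coordinates. This makes sense at the \emph{flat points} of Definition \ref{flat}. A point is flat if $M$ is spherical near it. For $n=2$, the flat points are exactly the zeros of $S$.

\begin{theorem}\label{mass}
Let $M$ be a closed connected strictly pseudoconvex CR manifold of dimension $2n+1\ge5$ with positive CR Yamabe constant, and let $q$ be a flat point. Then $A_q>0$, unless $M$ is CR equivalent to the standard sphere.
\end{theorem}

We also settle the last open case of the minimizer problem in dimension at least five, that of spherical five-manifolds (see \cite{C}).

\begin{cor}\label{min}
The CR Yamabe constant is attained on every closed connected strictly pseudoconvex CR manifold of dimension at least five.
\end{cor}

We do not determine the largest dimension in which compactness always holds. For nonspherical manifolds the range $3\le n\le34$ remains open.

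To prove Theorem \ref{mass} we fill $M$ by the canonical model of a Stein space, with its Cheng--Yau metric. A positive harmonic function with pole at $q$ determines a contact form on $M\setminus\{q\}$, and a divergence identity bounds its total Webster curvature. Using this contact form as a test function, we bound $A_q$ from below by an integral of squares.

The identity is in the spirit of Munteanu's integral Bochner estimate for harmonic functions on K\"ahler manifolds \cite{Mu,MW}. Einstein fillings were related to the scalar curvature of their boundary by Lee \cite{Lee} and, in the complex case, by Li and Wang \cite{LW}. At the singularities of the filling we need a gradient bound. Related results for compact spaces were obtained by Guo, Song and Sturm \cite{GSS}; we prove directly what we need. Our blow-up analysis uses the symmetry estimates of \cite{M,KMS}, as \cite{AHP} does. As in \cite{ATWZ}, it is carried out at a global maximum with the help of Green's formula. It does not rely on the results of \cite{AHP,ATWZ}.

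\medskip
\textbf{Organization of the paper:} Section \ref{S2} fixes the notation and defines the mass. Theorem \ref{mass} is proved in Section \ref{S3}, and Theorem \ref{compact} and Corollary \ref{min} in Section \ref{S4}. The Appendix determines the sign of a logarithmic coefficient.

\section{Preliminaries}\label{S2}

Throughout, $n\ge2$, $m=n+1$ and $dd^c=i\de\bar\de$. We write $d\theta=ih_{\alpha\bar\beta}\theta^\alpha\wedge\theta^{\bar\beta}$, $\Delta_bu=2\re u_\alpha{}^\alpha$ and $|\de_bu|^2=u_\alpha u^\alpha$, and we integrate against $\theta\wedge d\theta^n$. The form $\hat\theta=u^{2/n}\theta=e^{-\Upsilon}\theta$ has curvature
\begin{equation}\label{conf}
\hat R=u^{-1-2/n}Lu=e^{\Upsilon}\big(R+m\Delta_b\Upsilon-nm|\de_b\Upsilon|^2\big).
\end{equation}
If $\mathcal M_p\ne\emptyset$, then $L$ is a positive operator, which means that the CR Yamabe constant is positive. Its Green kernel is then positive, bounded by $Cd(x,y)^{-2n}$, and asymptotic on the diagonal to the Heisenberg fundamental solution. We use freely the Harnack inequality, the strong maximum principle and subelliptic estimates, all of which are uniform over smoothly bounded families of structures.

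\subsection{Normal coordinates}
Near a point $q$ we can realize $M$ as the hypersurface $\{r_F=0\}\subset\C^n\times\C$, where
\[
r_F=\im w-|z|^2-F(z,t),\qquad t=\re w,
\]
and the Taylor series of $F$ is in Chern--Moser normal form \cite{CM} to any prescribed order. A defining function $r$, positive on the pseudoconvex side, induces the contact form $\theta_r=-d^cr|_M$. We write $\theta_F$ for $\theta_{r_F}$. We use $(z,t,r_F)$ as coordinates and set
\[
s=|z|^2+r_F,\qquad w_0=t+is,\qquad \rho=|w_0|^{1/2}.
\]
The dilations $\delta_\lambda$ give weight one to $z$ and weight two to $t$ and $r_F$, and $\Xi$ is their generator. A bound $O(\rho^j)$ includes the corresponding weighted bounds on derivatives. We write $\av f$ for the average of $f$ over $U(n)$, acting on $z$. We put $\chi_\lambda=\chi(\rho/\lambda)$, where $\chi$ is a cut-off equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$.

The case $F=0$ is the Heisenberg group $\HH^n$, with operator $L_0$. The function $G_0=\rho^{-2n}$ satisfies $L_0G_0=0$ off the origin, and $c_0:=\int L_0(\chi_1G_0)>0$. On functions of $(s,t)$ we have $L_0=-2b_n\mathcal D_n$, where $\mathcal D_N=s(\de_s^2+\de_t^2)+N\de_s$. Note that
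\[
\mathcal D_N|w_0|^{-\gamma}=-\gamma(N-\gamma)s|w_0|^{-\gamma-2},\qquad
\mathcal D_N(s|w_0|^{-\gamma-1})=N|w_0|^{-\gamma-1}+O(s|w_0|^{-\gamma-2}).
\]
Hence, for $0<\gamma<N$ and small $c>0$, we have the barriers
\begin{equation}\label{barrier}
f_\gamma=|w_0|^{-\gamma}-cs|w_0|^{-\gamma-1}\asymp\rho^{-2\gamma},\qquad \mathcal D_Nf_\gamma\le-cN\rho^{-2\gamma-2}.
\end{equation}

Let $U=|w_0+i|^{-n}$. We need the following classification results.

\begin{theorem}\label{liouville}
\emph{(a)} \cite{MO} For $1<p<1+\frac2n$, the equation $L_0u=4nm\,u^p$ has no positive solution on $\HH^n$.

\emph{(b)} \emph{(}\cite{FV} for $n=2$, \cite{Li} for all $n$\emph{)} For $p=1+\frac2n$, its bounded positive solutions are the translates and dilates of $U$.

\emph{(c)} \cite{MU} The finite energy solutions of the linearization at $U$ are the tangent vectors to this family. In particular they are determined by their value and differential at $0$.
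\end{theorem}

\subsection{The mass}

\begin{defn}\label{flat}
The point $q$ is \emph{flat} if it has coordinates as above in which $F=O(\rho^{n+3})$ and $\av F=O(\rho^{2n+3})$.
\end{defn}

In normal form, the part $F_4$ of weight four is a harmonic polynomial of bidegree $(2,2)$ in $z$, which represents $S(q)$. The trace conditions exclude $|z|^4$, $t|z|^4$ and $|z|^6$, so $\av F=O(\rho^7)$ always. Thus, for $n=2$, the point $q$ is flat if and only if $S(q)=0$.

Let $T[F]$ be a quantity given by a smooth local formula in $F$ which commutes with $U(n)$ and has degree $j$ under dilations. At a flat point,
\begin{equation}\label{rule}
T[F]=T[0]+O(\rho^{j+m}),\qquad \av{T[F]}=T[0]+O(\rho^{j+2n+1}).
\end{equation}
Indeed, rescale the region $\rho\approx\lambda$ to unit size. Then $F$ becomes $O(\lambda^m)$ and $\av F$ becomes $O(\lambda^{2n+1})$. Averaging commutes with the linear part of $T$, and the remainder is $O(\lambda^{2m})$.

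In the next two lemmas $q$ is flat and $\theta=\theta_F$ near $q$.

\begin{lem}\label{exp}
Suppose that $Lh=0$ in a punctured neighbourhood of $q$ and $|h-G_0|\le C\rho^{1-n}$. Then $h=G_0+O(\rho^{1-n})$, and there is a constant $A(h)$ such that
\[
\av h=G_0+A(h)+O(\rho^{1/2}).
\]
If $L$ is positive, a positive multiple $G_q$ of its Green function satisfies these hypotheses.
\end{lem}

\begin{proof}
By \eqref{rule}, $LG_0=O(\rho^{-n-1})$ and $\av{LG_0}=O(\rho^{-1})$. The derivative bounds follow from subelliptic estimates on dyadic annuli. Averaging the equation
\[
L_0(h-G_0)=-LG_0-(L-L_0)(h-G_0)
\]
gives $L_0(\av h-G_0)=O(\rho^{-1})$. Since $\av h-G_0=o(\rho^{-2n})$, this holds across the origin. So $\av h-G_0$ is H\"older continuous with any exponent less than one, which gives the expansion. For the last assertion, cut off $G_0$ away from $q$ and correct it by the Green potential of an $O(\rho^{-n-1})$ function. This potential is bounded by $C\rho^{1-n}$.
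\end{proof}

The \emph{mass} at $q$ is $A_q=A(G_q)$. When $F=0$ it is the usual constant in the expansion $G_q=\rho^{-2n}+A_q+O(\rho)$.

\begin{lem}\label{test}
Suppose that $L$ is positive, and that $u\in C^2(M\setminus\{q\})$ satisfies $u=G_0+O(\rho^{1-n})$ and $\av u=G_0+o(1)$. Then
\[
\lim_{\nu\to0}\int_M\chi_\nu\,uLu\ge-c_0A_q .
\]
\end{lem}

\begin{proof}
Let $h=u-G_q=O(\rho^{1-n})$. Then $\int\chi_\nu uLu=\int\chi_\nu hLh+\int hL(\chi_\nu G_q)$. The first term tends to the energy of $h$, which is finite and nonnegative. By \eqref{rule}, the second equals $\int\av hL_0(\chi_\nu G_0)+O(\nu^2)$, which tends to $-c_0A_q$.
\end{proof}

\section{Proof of Theorem \ref{mass}}\label{S3}

For a K\"ahler metric we write $\Delta f=f_{i\bar i}$ and $|\de f|^2=f_if_{\bar i}$ in a unitary frame. A \emph{Fefferman function} is a local defining function $r$ such that $\omega_r=-dd^c\log r$ has volume form $r^{-m-1}(1+O(r^{m+1}))$ times a fixed multiple of Lebesgue measure. By \cite{F}, one is given by a local formula in $F$, and it is unique modulo $O(r^{m+2})$. We normalize so that $r=r_F$ when $F=0$.

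Let $\xi=N+iT$ be the $(1,0)$ field with $\xi r=1$ that is $dd^cr$-orthogonal to $\ker\de r$, and let $\kappa=-r_{i\bar j}\xi^i\xi^{\bar j}$. By \cite{GL}, the metric $\omega_r$ satisfies
\begin{equation}\label{GL}
\begin{split}
|\de f|^2&=r|\de_bf|^2+\frac{r^2}{1+\kappa r}|\xi f|^2,\\
\Delta_rf&=r\Big(\tfrac12\Delta_bf-nNf+\frac r{1+\kappa r}(N^2+T^2+D)f\Big).
\end{split}
\end{equation}
Here $D$ is a smooth vector field, and $\de_b,\Delta_b$ refer to the level sets of $r$. Moreover, $\theta_r$ has Webster curvature $nm\kappa$ \cite{LL}.

\subsection{The K\"ahler--Einstein filling}

Since $n\ge2$, $M$ is embeddable \cite{BdM}. It is therefore the smooth boundary of a normal Stein space $X$ with finitely many singular points (\cite{HL}, after normalization). These singularities are algebraic \cite{Ar}. By \cite{BCHM} (see \cite[Theorem 1.31]{K}) there is a projective modification $X_c\to X$, an isomorphism over the regular part, such that $X_c$ has canonical singularities and relatively ample canonical class.

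Let $\pi:Y\to X_c$ be a log resolution which is an isomorphism over the regular part. Choose an effective divisor $E$, whose support is the exceptional locus $\bigcup E_i$, such that $-E$ is $\pi$-ample. The interior of $Y$ is a complex manifold of dimension $m$, and $E$ is compact, possibly empty. Fix a neighbourhood $\Omega\Subset Y$ of $E$, the complement of a collar of $M$. Put $a=m+\frac12$.

\begin{prop}\label{KE}
There are K\"ahler metrics $\omega_\e$ on $Y$ which converge, as a sequence $\e\to0$, smoothly on compact subsets of $Y\setminus E$ to a metric $\omega$ of finite volume near $E$, with the following properties.
\begin{enumerate}
\item[(i)] $\operatorname{Ric}(\omega)=-(m+1)\omega$.
\item[(ii)] For every Fefferman function $r$, the difference $\omega_\e-\omega_r$ and all its covariant derivatives are $O(r^a)$, uniformly in $\e$.
\item[(iii)] There are cut-offs $\eta_j\to1$, vanishing near $E$ and equal to $1$ outside $\Omega$, such that $\int|\de\eta_j|^2\log^2(2+|f|)\,\omega^m\to0$ for every $f\in L^2(\Omega,\omega^m)$.
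\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: reference data.} We regard smooth Hermitian metrics on the $\mathbb Q$-line bundle $-K_{X_c}$ as volume forms $\mu$. Because $K_{X_c}$ is relatively ample and $X$ is Stein, there is one, $\mu_1$, with $dd^c\log\mu_1$ K\"ahler and with growth $r^{-1}$ at $M$. Near $M$, the local volume forms $\omega_r^m$ agree up to factors $1+O(r^{m+1})$, and we patch them into a form $\mu_0$. Let $\mu$ be a regularized maximum of $\mu_0$ and $C\mu_1$, with $C$ large. Then
\[
\hat\omega=\tfrac1{m+1}dd^c\log\mu
\]
is K\"ahler on $X_c$, and $\hat\omega=\omega_r+O(r^{m+1})$ near $M$. We have $\hat\omega^m\le C\mu$, since $X_c$ is normal. On $Y$, the form $\mu$ is $\prod|s_{E_i}|^{2d_i}$ times a smooth volume form, where $d_i\ge0$ since the singularities are canonical.

Choose $\psi=\log|s_E|^2\le0$, with compact support in $\Omega$, so that $\Theta=dd^c\psi|_{Y\setminus E}$ makes $\omega_Y=\hat\omega+\e_0\Theta$ K\"ahler on $Y$. Define $\mu_\e$ by replacing $|s_{E_i}|^2$ with $|s_{E_i}|^2+\e$ near $E$. Put $\hat\omega_\e=\hat\omega+\e'\Theta$, where $\e'>0$ tends to zero so fast that $\hat\omega_\e^m\le C\mu_\e$. This metric is complete and has bounded geometry. By \cite[Theorem 4.4]{CY} there is a bounded solution $v_\e$ of
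\[
\omega_\e^m=e^{(m+1)v_\e}\mu_\e,\qquad \omega_\e=\hat\omega_\e+dd^cv_\e,
\]
with $\omega_\e$ equivalent to $\hat\omega_\e$. Below, the maximum principle is that of Omori and Yau.

\emph{Step 2: uniform estimates.} The maximum principle gives $v_\e\le C$. For a lower bound, note that $|\de\psi|_{\omega_Y}$ grows at least like a positive power of $e^{-\psi}$ at $E$. Fix a small $\gamma>0$. For all small $\gamma'>0$, the function $v_0=\gamma e^{\gamma\psi}+\gamma'\psi$ satisfies
\[
(\hat\omega_\e+dd^cv_0)^m\ge ce^{m\gamma\psi}(1+|\de\psi|^2_{\omega_Y})\,\omega_Y^m\ge c'\mu_\e\qquad\text{on }Y\setminus E.
\]
Since $v_\e-v_0\to+\infty$ at $E$, the minimum principle gives $v_\e\ge v_0-C$. Letting $\gamma'\to0$, we get $|v_\e|\le C$.

We have $dd^c\log(\mu_\e/\omega_Y^m)\ge-C\omega_Y$, so the Aubin--Yau inequality reads
\[
\Delta_{\omega_\e}\log\operatorname{tr}_{\omega_Y}\omega_\e\ge-C\operatorname{tr}_{\omega_\e}\omega_Y .
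\]
Following Tsuji \cite{Ts}, apply the maximum principle to $\log\operatorname{tr}_{\omega_Y}\omega_\e-C'(v_\e-(\e_0-\e')\psi)$. Together with the equation, this gives
\begin{equation}\label{tsuji}
C^{-1}e^{C\psi}\omega_Y\le\omega_\e\le Ce^{-C\psi}\omega_Y .
\end{equation}
The Evans--Krylov and Schauder estimates now give convergence off $E$ along a sequence, and (i).

Near $M$ we have $\Delta_rr^\gamma=(\gamma(\gamma-m)+O(r))r^\gamma$, and $\gamma(\gamma-m)<m+1$ for $0<\gamma\le a$. As in \cite[\S6]{CY}, we compare $v_\e$ with $\pm Cr^\gamma$ in a collar, first for small $\gamma$ and then for $\gamma=a$. This gives $|v_\e|\le Cr^a$, and Schauder estimates give (ii).

\emph{Step 3: $\de\psi\in L^2(\omega)$.} The functions $\psi_j=\log\frac{e^\psi+e^{-j}}{1+e^{-j}}$ are smooth, supported in $\Omega$, and satisfy $dd^c\psi_j\ge-C\omega_Y$. With $\Sigma=\sum_k\omega_\e^k\wedge\hat\omega_\e^{m-2-k}$, Stokes' theorem gives
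\[
\int d\psi_j\wedge d^c\psi_j\wedge(\omega_\e^{m-1}-\hat\omega_\e^{m-1})=-\int v_\e\,(dd^c\psi_j)^2\wedge\Sigma .
\]
The right side is at most
\[
\sup|v_\e|\int_\Omega(dd^c\psi_j+2C\omega_Y)^2\wedge\Sigma=4C^2\sup|v_\e|\int_\Omega\omega_Y^2\wedge\Sigma,
\]
which is uniformly bounded, again by Stokes' theorem. Letting $\e\to0$ and then $j\to\infty$, we get
\[
\int d\psi\wedge d^c\psi\wedge\omega^{m-1}\le C+\int d\psi\wedge d^c\psi\wedge\hat\omega^{m-1}.
\]
Each $\pi(E_i)$ has dimension at most $m-2$. So if $E_i=\{z_i=0\}$ locally, then $dz_i\wedge d\bar z_i\wedge\hat\omega^{m-1}$ vanishes on $E_i$. The last integrand is therefore $O(\sum|z_i|^{-1})$, which is integrable.

\emph{Step 4: cut-offs.} Let $\eta_j=1-\chi(-\psi/j)$. By Step 3, $j^2\int|\de\eta_j|^2\to0$. By \eqref{tsuji}, $|\de\eta_j|^2\le e^{Cj}$. The set $|f|\le e^{Cj}$ thus contributes $o(1)$ to the integral in (iii). On its complement the integrand is at most the integrable function $|f|\log^2(2+|f|)$, and the support of $\de\eta_j$ shrinks to $E$.
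\end{proof}

\subsection{A harmonic function with pole at $q$}

Near the flat point $q$, let $r$ be the Fefferman function in the coordinates $(z,w)$, and put $K_*=r^m|w|^{-2m}$. Integrals over $Y\setminus E$ are taken against a fixed multiple of $\omega^m$, chosen in Lemma \ref{flux}.

\begin{prop}\label{harm}
There is a positive harmonic function $K$ on $(Y\setminus E,\omega)$ with the following properties.
\begin{enumerate}
\item[(i)] For any smooth defining function $r$, the quotient $K/r^m$ is positive and $C^2$ up to $M\setminus\{q\}$.
\item[(ii)] Near $q$ we have $K/K_*=1+O(\rho^m)$, with derivatives up to order two.
\item[(iii)] On $\Omega\setminus E$, the functions $\log K$ and $|\de K|$ are bounded, and $\nabla^2K\in L^2$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: existence.} By \eqref{GL}, the operator $\mathcal Lk=r^{-m-1}\Delta_r(r^mk)$ has the form
\begin{equation}\label{calL}
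\mathcal L=\tfrac12\Delta_b+\frac1{1+\kappa r}\big(rN^2+(m+1)N+rT^2\big)+rD'+c',
\end{equation}
with a smooth vector field $D'$ and a smooth function $c'$. When $F=0$, it acts as $\mathcal D_{2m}$ on functions of $(s,t)$, so it annihilates $|w|^{-2m}$. By \eqref{barrier}, \eqref{rule} and Proposition \ref{KE}(ii), near $q$ we have, uniformly in $\e$,
\[
|\Delta_{\omega_\e}K_*|\le Cr^{m+1}\rho^{-3m-2},\qquad \Delta_{\omega_\e}(r^mf_{3m/2})\le-cr^{m+1}\rho^{-3m-2}.
\]
For a global defining function $\tilde r$ and large $C$, we also have $\pm\Delta_{\omega_\e}(\tilde r^m\pm C\tilde r^{m+1})\ge\tilde r^{m+1}$ in a collar. Let $b_1$ be $\tilde r^m-C\tilde r^{m+1}$, truncated at a small positive level and extended as a constant. It is superharmonic on $Y$.

Let $\eta$ be a cut-off equal to $1$ near $q$ and with small support. For suitable constants, $b=C_1\eta r^mf_{3m/2}+C_2b_1$ satisfies $\Delta_{\omega_\e}b\le-|\Delta_{\omega_\e}(\eta K_*)|$. Solving Dirichlet problems on an exhaustion, we obtain an $\omega_\e$-harmonic function $K_\e$ with $|K_\e-\eta K_*|\le b$. It is positive near $q$ and tends to zero on $M\setminus\{q\}$, so it is positive everywhere.

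Let $K$ be a subsequential limit. Then $K=K_*(1+O(\rho^m))$ pointwise near $q$. Comparison with $\tilde r^m+C\tilde r^{m+1}$ gives $K\ge c\tilde r^m$ in a collar. By the maximum principle for $K_\e$, $\log K$ is bounded on $\Omega$.

\emph{Step 2: boundary regularity.} Use the flow of $N$ to get coordinates $(x,r)$ on a collar, and substitute $r=|\zeta|^2$ with $\zeta\in\C^{m+1}$. Then $rN^2+(m+1)N$ becomes $\Delta_\zeta=\sum\de_{\zeta_j}\de_{\bar\zeta_j}$. Thus $\mathcal L$ becomes a smooth H\"ormander sum of squares of step two, up to horizontal first order terms and a potential. Its vector fields are the horizontal fields of the level sets, the derivatives in $\zeta$, and the multiples of $T$ by $\re\zeta_j$ and $\im\zeta_j$.

The function $k=K/r^m$ is locally bounded away from $q$, and
\[
\mathcal Lk=r^{-m-1}(\Delta_r-\Delta_\omega)K .
\]
By interior elliptic estimates, the right side and all its covariant derivatives are $O(r^{a-1})$. Each of the vector fields above has $\omega$-length $O(r^{-1/2})$, so the right side has three bounded derivatives along them. The equation holds across $\{\zeta=0\}$, because this set has codimension greater than two.

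By the $L^p$ estimates of \cite{RS}, the derivatives of $k$ of weight at most five lie in every $L^p_{\rm loc}$. Those of weight at most four are therefore continuous. Since
\[
\de_rk(x,r)=\int_0^1\varsigma^m(\Delta_\zeta k)(x,\varsigma r)\,d\varsigma,
\]
the function $k$ is $C^2$ in $(x,r)$. This proves (i). The same estimate, applied to $k-|w|^{-2m}$ on dyadic regions $\rho\approx\lambda$ rescaled to unit size, proves (ii).

\emph{Step 3: the Hessian near $E$.} A harmonic function $f$ on a K\"ahler manifold satisfies $(ff_i)_{\bar i}=|\de f|^2$ and $(f_{i\bar j}f_j)_{\bar i}=|f_{i\bar j}|^2$. Apply these identities to $K_\e$ on $Y$ and use Fatou's lemma. We find that $\sigma=|\de K|^2$ and $\alpha_1^2=|K_{i\bar j}|^2$ are integrable near $E$.

Put $\alpha_2=|K_{ij}|$, $x_i=K_{ij}K_{\bar j}$ and $y_i=K_{i\bar j}K_j$. Then
\[
\sigma_i=x_i+y_i,\qquad (x_i)_{\bar i}=\alpha_2^2-(m+1)\sigma,\qquad (y_i)_{\bar i}=\alpha_1^2 .
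\]
Let $\Psi$ be concave and increasing, with $\Psi(0)=0$ and $\Psi'(0)=1$. Since $\Psi(\sigma)/\sigma$ is decreasing in $\sigma$ and $|x|^2\le\sigma\alpha_2^2$,
\[
\re\Big(\frac{\Psi(\sigma)}\sigma(x_i-y_i)\Big)_{\bar i}\ge\Psi'(\sigma)\alpha_2^2-\alpha_1^2-(m+1)\sigma .
\]
Multiply by $\eta_j^2$ and integrate over $\Omega$. With $C$ independent of $j$ and $\Psi$, this gives
\begin{equation}\label{cacc}
\int_\Omega\eta_j^2\Psi'(\sigma)\alpha_2^2\le C+2\int_\Omega\eta_j|\de\eta_j|\frac{\Psi(\sigma)}{\sqrt\sigma}(\alpha_1+\alpha_2).
\end{equation}

First take $\Psi=\log(1+\sigma)$. Then $\Psi/\sqrt\sigma\le C\log(2+\sigma)/\sqrt{1+\sigma}$. The Cauchy--Schwarz inequality and Proposition \ref{KE}(iii) show that $\alpha_2^2/(1+\sigma)$ is integrable. Next take $\Psi=\sigma/(1+\sigma/l)$. Then $\Psi/\sqrt\sigma\le C_l/\sqrt{1+\sigma}$, so the last term in \eqref{cacc} tends to zero as $j\to\infty$. Letting $l\to\infty$, we obtain $\alpha_2\in L^2$.

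\emph{Step 4: the gradient near $E$.} We have $\Delta\sigma=\alpha_1^2+\alpha_2^2-(m+1)\sigma$ and $|\de\sigma|^2\le2\sigma(\alpha_1^2+\alpha_2^2)$. Hence $W=\sqrt{1+\sigma}+\frac{m+1}4K^2$ is subharmonic, and $\de W\in L^2(\Omega)$. For $l>\max_{\de\Omega}W$, test with $\eta_j^2\min\{(W-l)_+,1\}$. This gives
\[
\int_{\Omega\cap\{l<W<l+1\}}\eta_j^2|\de W|^2\le2\int_\Omega|\de\eta_j||\de W|\longrightarrow0 .
\]
So $W\le l$, which proves (iii).
\end{proof}

\subsection{A divergence identity}

For a smooth real function $\varphi$ on an open subset of $Y\setminus E$, set
\begin{gather*}
B_{i\bar j}=\varphi_{i\bar j}-\delta_{ij},\qquad H_{ij}=\varphi_{ij}+\varphi_i\varphi_j,\qquad \beta=B_{i\bar i},\\
P=|\de\varphi|^2,\qquad Q=1-P,\qquad \Lambda=\beta+mQ .
\end{gather*}
Let $B^\circ$ be the trace-free part of $B$. Note that $\Lambda=0$ exactly when $e^{-m\varphi}$ is harmonic. Define
\[
\mathcal J_i=e^{-n\varphi}\big[(n+2)(B_{i\bar j}\varphi_j-\beta\varphi_i)+n(H_{ij}\varphi_{\bar j}-\Lambda\varphi_i)\big].
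\]

\begin{prop}\label{identity}
We have
\[
\re\mathcal J_{i,\bar i}=e^{-n\varphi}\Big[(n+2)|B^\circ|^2+n|H|^2-n\Lambda\Big(\Lambda+\frac{n+2}m\beta\Big)\Big].
\]
\end{prop}

\begin{proof}
Write $\Div V=e^{n\varphi}\re(e^{-n\varphi}V_i)_{\bar i}$, and put
\[
\mathsf b=B_{i\bar j}\varphi_{\bar i}\varphi_j,\qquad \mathsf h=\re H_{ij}\varphi_{\bar i}\varphi_{\bar j},\qquad \beta'=\re\beta_i\varphi_{\bar i}.
\]
Differentiating $P$ gives
\begin{equation}\label{dQ}
Q_i=-H_{ij}\varphi_{\bar j}-B_{i\bar j}\varphi_j-Q\varphi_i .
\end{equation}
The K\"ahler condition gives $B_{i\bar j,\bar i}=\beta_{\bar j}$, and the Einstein condition gives $\varphi_{ij\bar i}=\beta_j-(m+1)\varphi_j$. Therefore
\begin{align*}
\Div(B_{i\bar j}\varphi_j)&=\beta'+|B|^2+\beta-n\mathsf b,\\
\Div(H_{ij}\varphi_{\bar j})&=\beta'+|H|^2+P\beta+\mathsf b-m\mathsf h,\\
\Div(\beta\varphi_i)&=\beta'+\beta(m+\beta-nP),\\
\Div(Q\varphi_i)&=-\mathsf b-\mathsf h+mQ^2+\beta Q .
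\end{align*}
It follows that
\begin{align*}
\Div(B_{i\bar j}\varphi_j-\beta\varphi_i)&=|B^\circ|^2-\tfrac nm\beta\Lambda-n\mathsf b,\\
\Div(H_{ij}\varphi_{\bar j}-\Lambda\varphi_i)&=|H|^2-\Lambda^2+(n+2)\mathsf b .
\end{align*}
In the combination that defines $\mathcal J$, the terms in $\mathsf b$ cancel.
\end{proof}

By \eqref{dQ} we can also write
\begin{equation}\label{J2}
\mathcal J_i=e^{-n\varphi}\big[2B_{i\bar j}\varphi_j-nQ_i-(2m\beta+n(n+2)Q)\varphi_i\big].
\end{equation}

\begin{lem}\label{flux}
Suppose that locally $\varphi=-\log r+\Upsilon$, where $\Upsilon$ is $C^2$ up to $M\setminus\{q\}$. Let $\hat\theta=e^{-\Upsilon}\theta_r=u^{2/n}\theta$. Let $\phi$ be smooth on $Y\cup M$ and vanish near $E\cup\{q\}$. With a suitable normalization of the volume of $Y$, depending only on $n$,
\[
\int_M\phi\,uLu=-\int_Y\re\big(\phi\,\mathcal J_{i,\bar i}+\mathcal J_i\phi_{\bar i}\big).
\]
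\end{lem}

\begin{proof}
By \eqref{GL} and Proposition \ref{KE}(ii),
\[
\beta=r\big(\tfrac12\Delta_b\Upsilon-nN\Upsilon\big)+O(r^2),\qquad Q=r\big(\kappa+2N\Upsilon-|\de_b\Upsilon|^2\big)+O(r^2),
\]
and $Q/r$ is $C^1$ up to the boundary. By \eqref{conf},
\begin{equation}\label{Rhat}
m(2\beta+nQ)=e^{-\varphi}\hat R+o(r).
\end{equation}
The gradients of $\varphi$, $\log r$ and $\phi$ have Euclidean length $O(r)$, and $B=dd^c\Upsilon+O(r^a)$. Hence the $B$-term of \eqref{J2} contributes $O(r^{n+2})$ when paired with $\de\log r$ or $\de\phi$. Also $\re Q_i(-\log r)_{\bar i}=-Q+O(r^2)$. Thus
\[
\re\mathcal J_i(-\log r)_{\bar i}=-m(2\beta+nQ)e^{-n\varphi}+O(r^{n+2})=-e^{-m\varphi}\hat R+o(r^m).
\]
Similarly $\mathcal J_i\phi_{\bar i}=O(r^{n+2})$, which is integrable. The volume form is asymptotic to a constant multiple of $r^{-m-1}dr\wedge\theta_r\wedge d\theta_r^n$. So the outward flux of $\phi\mathcal J$ at $M$ is a positive multiple of
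\[
-\int_M\phi\hat R\,\hat\theta\wedge d\hat\theta^n=-\int_M\phi\,uLu .
\]
The divergence theorem gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mass}]
Let $\varphi=-\frac1m\log K$, so that $\Lambda=0$. Near $q$, let $\varphi_*=-\frac1m\log K_*=-\log r+\log|w|^2$. For small $\lambda$, define
\[
\varphi^\lambda=\varphi_*+\chi_\lambda(\varphi-\varphi_*),
\]
and let $u_\lambda$ be the function on $M\setminus\{q\}$ associated with $\varphi^\lambda$ in Lemma \ref{flux}. Near $q$ we have $u_\lambda=(r/r_F)^{n/2}|w|^{-n}$. By \eqref{rule}, it satisfies the hypotheses of Lemma \ref{test}.

We apply Lemma \ref{flux} to $\varphi^\lambda$ with $\phi=\eta_j\chi_\nu$ and $2\nu<\lambda$. There are three error terms.

\emph{The singular set.} By Proposition \ref{harm}(iii), $\mathcal J\in L^2(\Omega)$. So the term containing $\de\eta_j$ tends to zero as $j\to\infty$.

\emph{The region $\rho\le2\lambda$.} With respect to $\omega_r$, the function $\varphi_*$ has $B=0$. Its quotient $Q/r$ is a smooth local expression in $F$, of degree $-2$, which vanishes for $F=0$. By \eqref{rule} and Proposition \ref{harm}(ii), the quantities $\beta$ and $\Lambda$ of $\varphi^\lambda$ are bounded by $Cr\rho^{m-2}$. The measure $e^{-n\varphi^\lambda}\omega^m$ is comparable to $r^{-2}\rho^{-4n}dr\,dz\,dt$. So the $\Lambda$-term in Proposition \ref{identity} contributes at most
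\[
C\int_{\rho\le2\lambda}\rho^{2m-4-4n}\,dr\,dz\,dt\le C\lambda^2 .
\]

\emph{The pole.} The term containing $\de\chi_\nu$ involves only $\varphi_*$. Replacing $\omega$ by $\omega_r$ changes it by $O(\nu^{2a-2n})$. By \eqref{GL} and \eqref{J2}, the integrand is then smooth up to the boundary. It is a local expression in $F$ which vanishes for $F=0$, and its integral has degree $-2n$. By the second estimate in \eqref{rule}, the integral is $O(\nu)$.

Let $j\to\infty$, then $\nu\to0$, and then $\lambda\to0$. Lemma \ref{test} and Proposition \ref{identity} give
\begin{equation}\label{massformula}
c_0A_q\ge\int_{Y\setminus E}e^{-n\varphi}\big((n+2)|B^\circ|^2+n|H|^2\big)\ge0 .
\end{equation}

Suppose now that $A_q=0$. Then $H=0$ and $B=-Q\omega$. Since $B$ is closed, $Q$ is constant, and it vanishes by its boundary behaviour. By \eqref{Rhat}, the contact form $\hat\theta=-d^ce^{-\varphi}|_{M\setminus\{q\}}$ has zero Webster curvature. In particular it is smooth, by hypoellipticity.

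The equation $H=0$ says that $V=\nabla^{1,0}e^\varphi$ is holomorphic. By \eqref{GL}, $V$ is $C^1$ up to $M\setminus\{q\}$. The field $\im V$ preserves $\varphi$ and the complex structure, so it is tangent to $M$ and preserves $\hat\theta$. Since $P=1$, $\hat\theta(\im V)$ is a nonzero constant. Hence the Reeb field $\hat T$ of $\hat\theta$ is an infinitesimal CR automorphism of $M\setminus\{q\}$.

Infinitesimal automorphisms correspond to the parallel sections of a smooth vector bundle with connection over $M$ \cite{Cap}. So $\hat T$ extends smoothly across $q$. Its contact Hamiltonian $\theta_F(\hat T)$ is $O(\rho^4)$. Its coefficients are therefore $O(\rho^3)$, and its $1$-jet at $q$ vanishes. A nonzero Killing field of a Riemannian metric cannot have a vanishing $1$-jet. Hence the CR automorphism group of $M$ is not compact, and by Schoen's theorem \cite{S}, $M$ is CR equivalent to the sphere.
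\end{proof}

\section{Compactness}\label{S4}

We use the Pohozaev identity in the following form. On $\HH^n$, put
\[
\mathcal P_R(v)=\int(1-\chi_R)(\Xi v+nv)L_0v .
\]
For compactly supported $v$, dilation invariance of the energy gives $\int(\Xi v+nv)L_0v=0$. So the quadratic form $\mathcal P_R$ depends only on $v$ near the annulus $R\le\rho\le2R$, and it extends to functions singular at the origin. For $h$ as in Lemma \ref{exp},
\begin{equation}\label{Plimit}
\lim_{R\to0}\mathcal P_R(h)=nc_0A(h).
\end{equation}
Indeed, $\mathcal P_R(G_0)$ is independent of $R$ and scales like $R^{-2n}$, so it vanishes. Next, $\mathcal P_R(h-G_0)=O(R^2)$. Finally, the cross term depends only on $\av h-G_0=A(h)+O(\rho^{1/2})$, and $\mathcal P_R(G_0+A)=nc_0A$ for a constant $A$.

\subsection{Blow-up analysis}

Let $n=2$. After multiplying the solutions by constants, we may write the equation as $Lu=24u^p$. Suppose that $u_i$ are solutions with $u_i(x_i)=\max u_i\to\infty$ and $x_i\to\bar x$. We pass to subsequences freely and usually omit the index. Put $\tau=2-p$ and $\e=u_i(x_i)^{-(p-1)/2}$.

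Take normal coordinates at $x_i$, with uniform bounds. The isotropy group of the sphere acts transitively on $1$-jets of contact forms. So we can arrange that $\theta_F=f\theta$ with $f(x_i)=1$ and $df(x_i)=0$. Extend $f$ to $M$ with uniform bounds. Let $L_\e$ be the operator of $\e^{-2}f\theta$, and let $v=u_i/(fu_i(x_i))$. In the dilated coordinates,
\[
L_\e v=24f^{-\tau}v^p,\qquad v\le C,\qquad v(0)=1,\qquad dv(0)=0 .
\]
By Theorem \ref{liouville}, $\tau\to0$ and $v\to U$ smoothly on compact sets.

Fix a small $r_0>0$. Let $\ell$ be the largest number not exceeding $r_0/\e$ such that
\begin{equation}\label{ell}
v\le2U\quad\text{on }B_\ell=\{\rho\le\ell\}.
\end{equation}
Then $\ell\to\infty$, and we may assume that $\e\ell\to\lambda\in[0,r_0]$.

Put $\varrho=1+\rho$ and $\sigma=|F_4|$. In the dilated coordinates the graph function is $\e^{-2}F\circ\delta_\e$. Let $\e^2L_1$ and $\e^4L_2$ be the terms of $L_\e$ that are linear and quadratic in $F_4$. As in \eqref{rule}, on $B_\ell$ the operator $L_\e-L_0-\e^2L_1$ maps $O(\varrho^j)$ to $O(\e^3\varrho^{j+1})$. Since $\av F=O(\rho^7)$, we also have
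\begin{equation}\label{avU}
\av{(L_\e-L_0-\e^4L_2)U}=O(\e^5\varrho^{-1}).
\end{equation}
The function $L_1G_0$ is homogeneous of degree $-4$. Convolving it with the fundamental solution, we get $g=O(\sigma\rho^{-2})$, homogeneous of degree $-2$, with $L_0g=-L_1G_0$.

\begin{lem}\label{sym}
On $B_{\ell/2}$, the error $e=v-U-\e^2\chi_1g$ satisfies
\[
e=O\big(\sigma\e^2\varrho^{-3}+(\tau+\ell^{-3})\varrho^{-1}\big).
\]
\end{lem}

\begin{proof}
By \eqref{ell}, $|f^{-\tau}v^p-v^2|\le C\tau\varrho^{-7}$. Also $U-G_0=O(\rho^{-6})$ at infinity. Hence, on $B_\ell$,
\[
\big|L_\e e-24(v+U)e\big|\le C\sigma\e^2\varrho^{-6}+C(\tau+\e^3)\varrho^{-3},
\]
and $|e|\le C\ell^{-4}$ on $\de B_\ell$. Take $r_0$ small and $R_0$ large. By \eqref{barrier}, for $\gamma=\frac12$ and $\gamma=\frac32$,
\[
\big(L_\e-24(v+U)\big)f_\gamma\ge c\rho^{-2\gamma-2}\quad\text{on }B_\ell\setminus B_{R_0}.
\]
With $\mathsf m=\max_{B_{R_0}}|e|$, the maximum principle gives
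\[
|e|\le C(\mathsf m+\sigma\e^2)\varrho^{-3}+C(\tau+\ell^{-3})\varrho^{-1}.
\]

Suppose that $\mathsf m/(\sigma\e^2+\tau+\ell^{-3})$ is unbounded. Then $e/\mathsf m$ subconverges to a nonzero solution of $L_0e_\infty=48Ue_\infty$ which is $O(\varrho^{-3})$, and so has finite energy. Its value and differential vanish at $0$, which contradicts Theorem \ref{liouville}(c). This proves the pointwise bound. The derivative bounds follow from the Harnack inequality for $v$ and subelliptic estimates on dyadic annuli.
\end{proof}

\begin{lem}\label{sign}
We have $\sigma(\e\ell)^2\to0$. The functions $\ell^4v\circ\delta_\ell$ converge on $\{0<\rho<1\}$ to a function $h$. For the limiting structure the origin is flat, $h$ satisfies the hypotheses of Lemma \ref{exp}, and $A(h)\le0$.
\end{lem}

\begin{proof}
Let $R=\vartheta\ell$ with $0<\vartheta<\frac14$ fixed. In $\mathcal P_R(v)$, substitute
\[
L_0v=24f^{-\tau}v^p-(L_\e-L_0)v .
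\]
After integration by parts, the first term contributes
\[
-\frac{48\tau}{p+1}\int(1-\chi_R)f^{-\tau}v^{p+1}-\frac{24}{p+1}\int\Xi\big((1-\chi_R)f^{-\tau}\big)v^{p+1}\le-c\tau+CR^{-5}.
\]

In the second term we insert $v=U+\e^2\chi_1g+e$. By Lemma \ref{sym}, the terms containing $e$ are bounded by
\begin{multline*}
C\int_{B_{2R}}(\sigma\e^2\varrho^2+\e^3\varrho^3)\varrho^{-6}\big(\sigma\e^2\varrho^{-3}+(\tau+\ell^{-3})\varrho^{-1}\big)\\
\le C\sigma^2\e^4+C\ell^{-5}R+o(\tau).
\end{multline*}
For the other terms we use \eqref{avU}, the relation $\Xi G_0+2G_0=-2G_0$, and $\Xi g+2g=0$. They equal
\[
2\mathfrak a\,\e^4\log R+O(\sigma^2\e^4+\e^5R),\qquad \mathfrak a=\oint G_0(L_1g+L_2G_0).
\]
Here, for a function homogeneous of degree $-6$, $\oint$ denotes the coefficient of $\log R$ in its integral over $B_R\setminus B_1$. By Lemma \ref{log}, $\mathfrak a\le-c\sigma^2$. Thus, for large $i$,
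\[
\mathcal P_R(v)\le-c\tau-c\sigma^2\e^4\log R+C\vartheta\ell^{-4}+CR^{-5},
\]
with $c$ and $C$ independent of $\vartheta$.

By \eqref{ell}, $|\mathcal P_R(v)|\le CR^{-4}$. It follows that $\tau=O(\ell^{-4})$ and $\sigma(\e\ell)^2\to0$. So the limit of the graph functions $(\e\ell)^{-2}F\circ\delta_{\e\ell}$ has no term of weight four, and the origin is flat for it. By \eqref{ell} the limit $h$ exists and solves the limiting linear equation. Lemma \ref{sym} gives $|h-G_0|\le C\rho^{-1}$. Finally,
\[
\mathcal P_\vartheta(h)=\lim\ell^4\mathcal P_{\vartheta\ell}(v)\le C\vartheta,
\]
and \eqref{Plimit} gives $A(h)\le0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compact}]
Testing the equation with the first eigenfunction of $L$ bounds $\max u$ from below. By the Harnack inequality and subelliptic estimates, it is then enough to rule out the blow-up sequence above.

Let $n=2$. Write Green's formula for $v$ on the whole of $M$ as $v=v_1+v_2$, where $v_1$ is the potential of the part of $24f^{-\tau}v^p$ that lies in $B_{\ell/2}$. Then $v_2\ge0$. We have $24\int U^2=c_0$. So by \eqref{ell} and dominated convergence, away from the origin,
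\[
\ell^4v_1\circ\delta_\ell\longrightarrow h_0=\begin{cases}\lambda^4G_{\bar x}\circ\delta_\lambda&\text{if }\lambda>0,\\ G_0&\text{if }\lambda=0.\end{cases}
\]
In particular $h\ge h_0$.

If $\lambda>0$, Lemma \ref{sign} shows that $S(\bar x)=0$ and $\lambda^4A_{\bar x}=A(h_0)\le A(h)\le0$. This contradicts Theorem \ref{mass}.

Suppose that $\lambda=0$. Then $h-G_0$ is nonnegative and $L_0$-harmonic, with a removable singularity at $0$, where its value is $A(h)\le0$. So $h=G_0$, and $v_2=o(\ell^{-4})$ on $\de B_{\ell/4}$. The Green kernel is at least $c\ell^{-4}$ on $B_{4\ell}\times B_{4\ell}$. Therefore
\begin{equation}\label{nomass}
\int_{B_{4\ell}\setminus B_{\ell/2}}v^p\longrightarrow0 .
\end{equation}

We claim that $v^{p-1}\le C\ell^{-2}$ on $\mathcal A=B_{2\ell}\setminus B_{3\ell/4}$. Otherwise, maximize $v^{(p-1)/2}$ times the distance to the boundary of $B_{4\ell}\setminus B_{\ell/2}$. This gives a point $y$ such that the ball about $y$ of radius $v(y)^{-(p-1)/2}$ lies in this annulus, and $v\le Cv(y)$ on that ball. By the Harnack inequality, the integral of $v^p$ over the ball is at least $c\,v(y)^{3-2p}$. Since $v\le C$ everywhere and $p>\frac32$, this contradicts \eqref{nomass}.

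The Harnack inequality now shows that $\ell^4v$ is bounded on $\mathcal A$. So $h$ extends to $\{0<\rho<2\}$ as an $L_0$-harmonic limit of $\ell^4v\circ\delta_\ell$, with $h\ge G_0$. By the strong maximum principle, $h=G_0$ there. But $\ell<r_0/\e$, so $v=2U$ at some point of $\de B_\ell$. Thus $h=2G_0$ at some point with $\rho=1$, a contradiction.

Now let $M$ be spherical, with $n$ arbitrary. Write the equation as $Lu=4nm\,u^p$, put $\tau=1+\frac2n-p$, take coordinates with $F=0$, and define $v$ and $\ell$ as before. Then $L_\e=L_0$ on $B_\ell$, and Lemma \ref{sym} is not needed. The first computation in the proof of Lemma \ref{sign} gives
\[
\mathcal P_R(v)\le CR^{2n+2-2n(p+1)}=o(\ell^{-2n})\qquad\text{for }R=\vartheta\ell .
\]
By \eqref{ell} and dominated convergence, $h=\lim\ell^{2n}v\circ\delta_\ell$ satisfies $L_0h=L_0G_0$ in the sense of distributions. So $h-G_0$ is smooth, and $A(h)\le0$ by \eqref{Plimit}. The rest of the proof is unchanged, with the powers $\ell^4$ and $\lambda^4$ replaced by $\ell^{2n}$ and $\lambda^{2n}$, and $3-2p$ by the negative exponent $n+1-np$.
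\end{proof}

\begin{proof}[Proof of Corollary \ref{min}]
By \cite{JL1,JL2}, the infimum is attained if it is nonpositive, if $M$ is the sphere, or if $M$ is not spherical. In the remaining case, the subcritical minimizers of \cite{JL1} are constant multiples of elements of $\mathcal M_p$. By Theorem \ref{compact}, they subconverge to a minimizer as $p\to1+\frac2n$.
\end{proof}

\appendix
\section{}

The following sign goes back to the test function estimate of \cite{JL2}; see also \cite{ATWZ}. We verify it in the coordinates used here.

\begin{lem}\label{log}
Let $n=2$, and let $F=F_4$ be a real harmonic polynomial of bidegree $(2,2)$. Then $\mathfrak a=\oint G_0(L_1g+L_2G_0)\le-c|F|^2$.
\end{lem}

\begin{proof}
Consider the hypersurface $\im w=\Phi(z)=|z|^2+\e^2F$. Its operator $L=L_0+\e^2L_1+\e^4L_2+\cdots$ is symmetric with respect to the density $\det(\Phi_{\alpha\bar\beta})$. Take series $u=\sum\e^{2j}u_j$ with $u_j$ homogeneous of degree $2j-4$. For two such series, let $[u,u']$ be $\oint$ of the coefficient of $\e^4$ in $uLu'\det(\Phi_{\alpha\bar\beta})$. Since $\oint$ annihilates divergences, this pairing is symmetric.

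For $u=G_0+\e^2g$ we have $Lu=\e^4(L_1g+L_2G_0)+\cdots$, so $[u,u]=\mathfrak a$. Any series with leading term $G_0$ has the form $u'=u+\e^2k+\cdots$, and
\[
[u',u']=\mathfrak a+\oint kL_0k\ge\mathfrak a .
\]
It is therefore enough to evaluate the pairing for $u'=|w|^{-2}=(t^2+\Phi^2)^{-1}$.

The fields $\de_\alpha+i\Phi_\alpha\de_t$ span $T^{1,0}$, and $R$ is the scalar curvature of the K\"ahler metric $\Phi_{\alpha\bar\beta}$. Put $\mathsf p=\Phi^{\alpha\bar\beta}\Phi_\alpha\Phi_{\bar\beta}$. On functions of $s=\Phi$ and $t$, we have $\Delta_b=2\mathsf p(\de_s^2+\de_t^2)+4\de_s$. Hence
\[
u'Lu'=-24(\mathsf p-\Phi)|w|^{-6}+R|w|^{-4},
\]
and
\[
\int_{\mathbb R}u'Lu'\,dt=-9\pi(\mathsf p-\Phi)\Phi^{-5}+\frac\pi2R\,\Phi^{-3}.
\]
Write $\Delta_z=\sum\de_\alpha\de_{\bar\alpha}$. Euler's relations and $\Delta_zF=0$ give, modulo $\e^6$,
\begin{gather*}
\mathsf p-\Phi=-\e^2F+\e^4|\de F|^2,\qquad \det(\Phi_{\alpha\bar\beta})=1-\tfrac12\e^4|\de\bar\de F|^2,\\
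R=\tfrac12\e^4\Delta_z|\de\bar\de F|^2 .
\end{gather*}
So $[u',u']$ is a positive multiple of the mean over $S^3$ of
\[
-9\pi\big(|\de F|^2+5F^2\big)+\frac\pi4\Delta_z|\de\bar\de F|^2 .
\]

For a harmonic polynomial $Z$ of bidegree $(j,k)$ on $\C^2$, the means of $|\de Z|^2$ and $|\bar\de Z|^2$ are $j(j+k+1)$ and $k(j+k+1)$ times the mean of $|Z|^2$. For any polynomial of bidegree $(2,2)$, applying $\Delta_z$ multiplies the mean by $6$. Thus, if $F^2$ has mean one, the means of $|\de F|^2$, $|\de\bar\de F|^2$ and $\Delta_z|\de\bar\de F|^2$ are $10$, $80$ and $480$. The total is $-135\pi+120\pi=-15\pi<0$.
\end{proof}

\end{document}
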